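# Linear representations of quotients by complex conjugation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y=X/\mathrm{conj}$, where $X$ is a nonsingular projective variety over $\mathbb R$ with real points. We show that in every complex linear representation of $\pi_1(Y)$, the image of the fundamental group of each real component has amenable closure, and that every such representation can be deformed to a unitary one. If $X$ is a ball quotient surface of large injectivity radius, then $Y$ is a closed negatively curved 4-manifold whose fundamental group has no discrete faithful linear representation.

## §1 Introduction

### 1.1. The main results

Throughout, $X$ is a connected nonsingular complex projective variety of positive dimension, and $\mathrm{conj}\colon X\to X$ is an anti-holomorphic involution with fixed point set $X_{\mathbb R}\ne\varnothing$. We put $Y=X/\mathrm{conj}$ and regard $X_{\mathbb R}$ as a subset of $Y$. For a surface $X$ the quotient is a closed smooth 4-manifold, and the basic problem is to find out which manifolds arise in this way. We study this problem for quotients which are not simply connected.

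**1.1.1. Theorem.** *Let $F$ be a component of $X_{\mathbb R}$ and $\rho\colon\pi_1(Y)\to GL_n(\mathbb C)$ any representation. Let $H\subset\pi_1(F)$ be the intersection of all subgroups of index at most $n!$. Then all eigenvalues of the elements of $\rho([H,H])$ have absolute value $1$, and the closure of $\rho(\pi_1(F))$ is amenable. In particular, $\rho(\pi_1(F))$ is virtually solvable if it is discrete.*

**1.1.2. Theorem.** *Every connected component of $\mathrm{Hom}(\pi_1(Y),GL_n(\mathbb C))$ contains a unitary representation. If $\pi_1(Y)$ has Kazhdan's property* (T), *then all its finite-dimensional complex representations have finite image.*

**1.1.3. Theorem.** *Let $X$ be a compact quotient of the complex $2$-ball whose injectivity radius exceeds a certain universal constant. Then $Y$ has a metric of negative sectional curvature, and no subgroup of finite index in $\pi_1(Y)$ is isomorphic to a discrete subgroup of $GL_n(\mathbb C)$, for any $n$. There are infinitely many such real surfaces $X$.*

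So these negatively curved 4-manifold groups do not embed in $GL_n(\mathbb Z)$ and have no Anosov representations.

Three examples show the limits of Theorem 1.1.1.

- The group $\pi_1(Y)$ itself can be free of any rank, as it is for curves.
- The image of $\pi_1(F)$ can be unbounded, as it is for abelian varieties.
- The statement fails for representations of $\pi_1(X)$, as ball quotients show.

Our results say nothing about simply connected quotients. In particular, they do not settle the Rokhlin conjecture on Arnold surfaces [F2]. Nor do we prove that the groups in Theorem 1.1.3 are non-linear, since faithful representations with non-discrete image are not excluded.

### 1.2. History of the subject

Most work on $Y$ concerns its decomposition into connected sums. It starts from the Kuiper–Massey theorem, $\mathbb{CP}^2/\mathrm{conj}\cong S^4$. Finashin [F1] decomposed the simply connected quotients of rational and Enriques surfaces; see [DK] for a survey. For locally symmetric surfaces, individual quotients were determined recently. Stipsicz and Szabó [SS] showed that the Cartwright–Steger ball quotient gives a manifold homeomorphic to $\mathbb{CP}^2\#(S^1\times S^3)$, and Szabó [Sz] obtained a homotopy sphere from a fake quadric.

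Hyperbolic groups without faithful representations were first derived from superrigidity of quaternionic lattices [K], [TT]. A hyperbolic group which is not residually finite is constructed in [O]. The obstruction in Theorem 1.1.3 is of a different kind: it comes from a single surface subgroup and uses no rigid representation.

The proofs rest on non-abelian Hodge theory [C], [S1]–[S3]. The action of a real structure on Higgs moduli was studied for curves in [BS]. Several techniques are borrowed. Lemma 3.2.1 uses the superadiabatic projectors of Nenciu [N]. Lemma 3.3.1 is a version of the Simpson–Mochizuki estimate of asymptotic orthogonality [Mo]. The metric in §6 comes from the slow change of cone angle of Gromov and Thurston [GT], in the polar coordinates around a real plane studied by Minemyer [Mi]. The main new step is Proposition 4.2.1.

### 1.3. Structure of the paper

Section 2 describes the harmonic bundles which descend to $Y$. Section 3 contains three local lemmas on differential equations with a large parameter. The three theorems are proved in §4, §5 and §6.

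## §2 Real harmonic bundles

### 2.1. Harmonic bundles and their moduli

Fix the rank $n$. Let $M$ be the reduced moduli space of stable integrable $\lambda$-connections on $X$ with vanishing rational Chern classes. It has a projection $\lambda\colon M\to\mathbb C$ with fibers $M_\lambda$, and $M_0$ parametrizes stable Higgs bundles. The group $\mathbb C^*$ acts on $M$ by multiplying the $\lambda$-connection. Universal families exist locally on $M$. We use the following known facts.

**2.1.1. Theorem** ([C], [S1], [S2], [S3]).

1. *An irreducible flat bundle $(E,\nabla)$ has a harmonic metric $h$, which is real analytic and unique up to a scalar. Write $\nabla=D+\theta+\theta^*$, with $D=\partial+\bar\partial$ unitary and $\theta$ of type $(1,0)$. Then $D+\lambda^{-1}\theta+\lambda\theta^*$ is flat for all $\lambda\ne0$. The assignment $\nabla\mapsto p=(E,\bar\partial,\theta)$ is a homeomorphism from the space of conjugacy classes of irreducible representations of $\pi_1(X)$ onto $M_0$.*
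2. *The formula $\sigma_p(\lambda)=(\bar\partial+\lambda\theta^*,\ \lambda\partial+\theta)$ defines a holomorphic section of $M\to\mathbb C$ through $p$.*
3. *Locally on $M$, the map $M\to\mathbb C$ is the projection of a product. The isomorphism type of the germ of $M_\lambda$ at $\sigma_p(\lambda)$ does not depend on $\lambda$.*

For (3) see [S3, §9]. Its second sentence is Simpson's isosingularity principle. Put $D''=\bar\partial+\theta$ and $D'=\partial+\theta^*$. The germ is governed by the Lie algebra of $\mathrm{End}\,E$-valued forms with differential $D''+\lambda D'$. By the $D'D''$-lemma this algebra is quasi-isomorphic, for every $\lambda$, to $(\ker D',D'')$.

### 2.2. Strata

Put $M^{(0)}=M$, and let $M^{(j+1)}$ be the reduced singular locus of $M^{(j)}$. We call the manifolds $Z=M^{(j)}-M^{(j+1)}$ the *strata*. They are $\mathbb C^*$-invariant. By 2.1.1(3), each stratum maps submersively to $\mathbb C$, the set $Z_0=Z\cap M_0$ is the corresponding stratum of $M_0$, and $\sigma_p$ lies in $Z$ whenever $p\in Z_0$.

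### 2.3. Flat bundles which descend to $Y$

A loop in $Y$ based at a real point lifts to a loop in $X$, so $\pi_1(X)\to\pi_1(Y)$ is onto. Hence the irreducible representations of $\pi_1(Y)$ form a subset $\mathcal R\subset M_0$.

The pull-back of flat bundles by $\mathrm{conj}$ exchanges the roles of $\partial,\theta^*$ and $\bar\partial,\theta$. It therefore acts on $M_0$ as the anti-holomorphic involution
$$\tau(E,\theta)=(\mathrm{conj}^*\bar E^\vee,\ \mathrm{conj}^*\bar\theta^\vee).$$
This involution preserves the strata and commutes with multiplication of $\theta$ by real numbers.

**2.3.1. Lemma.** *The set $\mathcal R$ is open and closed in the fixed point set of $\tau$. For $p=(E,\theta)\in\mathcal R$ the following hold.*

1. *$sp=(E,s\theta)\in\mathcal R$ for all $s>0$.*
2. *$\theta(v)$ is Hermitian for every vector $v$ tangent to $X_{\mathbb R}$.*
3. *The harmonic metrics $h_s$ of $(E,s\theta)$ can be normalized so that they all coincide over $X_{\mathbb R}$.*

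*Proof.* If $\tau p=p$, then by Schur's lemma $\mathrm{conj}$ has exactly two lifts $\pm\tilde c$ to linear involutions of the flat bundle, and they vary continuously with $p$. The bundle descends to $Y$ exactly when one of them, say $\tilde c$, is the identity over $X_{\mathbb R}$. The eigenvalues of an involution are locally constant, so this condition is open and closed. This also gives (1).

By uniqueness, $h$ is $\tilde c$-invariant. Hence so is $\theta+\theta^*$. At a real point the differential of $\mathrm{conj}$ sends $iv$ to $-iv$. So $\theta+\theta^*$ vanishes on $iv$, which is (2).

The pairing $h_s(e,\tilde c_se')$ defines an isomorphism $(E,s\theta)\to\tau(E,s\theta)$, and hence an isomorphism $(E,\theta)\to\tau(E,\theta)$. By stability it is independent of $s$ up to a scalar. Over a real point the pairing is $h_s$ itself, which gives (3). ∎

Write $\phi$ for the restriction of $\theta$ to $X_{\mathbb R}$. By (2), the flat connection $D+\lambda^{-1}\theta+\lambda\theta^*$ restricts to $D+(\lambda^{-1}+\lambda)\phi$. Thus *$D+t\phi$ is flat on $X_{\mathbb R}$ for all $t\in\mathbb C$.* It is unitary for $t=0$, and it is the given connection $\nabla$ for $t=2$. We shall show that, for generic $p$, its monodromy on $[H,H]$ does not depend on $t$.

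## §3 Formal projectors

### 3.1. Definition

Consider an operator $L=\varepsilon\frac d{dx}+B_0+\varepsilon B_1+\cdots$ with $B_0=\sum_{i=1}^m a_iP_i$. Here the $P_i$ are complementary projectors and the $a_i$ are distinct analytic functions. A point where two of the $a_i$ agree is called a *crossing*.

Away from the crossings, a formal gauge transformation makes $L$ block diagonal, because $\mathrm{ad}\,B_0$ is invertible on the off-diagonal blocks. So there are formal series
$$\Pi_i=P_i+\varepsilon\Pi_{i,1}+\varepsilon^2\Pi_{i,2}+\cdots,\qquad \Pi_i^2=\Pi_i,\qquad [L,\Pi_i]=0 .$$
We call them the *formal projectors* of $L$. With the index $i$ omitted, their coefficients satisfy
$$[B_0,\Pi_k]=-\Pi_{k-1}'-\sum_{j=1}^k[B_j,\Pi_{k-j}],\qquad 
\Pi_k-P\Pi_k-\Pi_kP=\sum_{0<j<k}\Pi_j\Pi_{k-j}. \tag{1}$$
With respect to $P$ and $1-P$, the first equation determines the off-diagonal blocks of $\Pi_k$ and the second determines the diagonal blocks. Hence the formal projectors are unique, and they are compatible with gauge transformations. The only denominators in their coefficients are the differences $a_i-a_j$.

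**3.1.1. Lemma.** *Suppose that $\phi$ is Hermitian and $D+t\phi$ is flat for all $t$ on a domain in $\mathbb R^d$. Suppose also that $\phi(\partial_1)$ has a constant number of distinct eigenvalues. Put $L_l=\varepsilon D_{\partial_l}+\phi(\partial_l)$. Then the formal projectors of $L_1$ commute with all $L_l$.*

*Proof.* The $L_l$ commute. So $G=[L_l,\Pi]$ is a formal series of endomorphisms which commutes with $L_1$. It satisfies $G=\Pi G+G\Pi$. Its lowest coefficient $G_0$ commutes with $\phi(\partial_1)$, and hence with $P$. Then $G_0=2PG_0$, so $G_0=0$. ∎

### 3.2. Constant monodromy

**3.2.1. Lemma.** *Let $a=\sum a_iP_i$ be a Hermitian matrix function on $[0,l]$. Suppose that $[0,l]$ is divided into finitely many closed intervals, on each of which the $P_i$ are analytic and the $a_i$ are distinct analytic functions. Assume that*

1. *all coefficients of the formal projectors of $\varepsilon\frac d{dx}+a$ have no poles and are continuous at the division points;*
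2. *$\int_0^l a_i\,dx=0$ for all $i$.*

*If $\Psi'=-ta\Psi$ and $\Psi(0)=1$, then $\Psi(l)=1$ for all $t\in\mathbb C$.*

*Proof.* We first show that
$$|\Pi_{i,k}|+|\Pi_{i,k}'|\le C^{k+1}k!\quad\text{on }[0,l]. \tag{2}$$
Surround one of the intervals by a thin complex contour, so that all crossings on or inside the contour lie on the interval. By the first assumption the $\Pi_{i,k}$ are holomorphic inside the contour. By the maximum principle and Cauchy's estimate, it suffices to bound them on the contour.

On a small disc centered at a point of the contour put $\|g\|_k=\sup\delta^k|g|$, where $\delta$ is the distance to the boundary of the disc. Cauchy's estimate gives $\|g'\|_k\le ek\|g\|_{k-1}$. By equations (1), the numbers $b_k=\|\Pi_k\|_k/k!$ satisfy
$$b_k\le C\Big(b_{k-1}+\sum_{0<j<k}b_jb_{k-j}\Big).$$
They are majorized by the Taylor coefficients of an algebraic function, so they grow at most geometrically. This proves (2).

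Fix a small $\kappa>0$. For large $|t|$ put $K=\lfloor\kappa|t|\rfloor$ and $Q_i=\sum_{k\le K}t^{-k}\Pi_{i,k}$. By (1) and (2),
$$Q_i=P_i+O(|t|^{-1}),\qquad Q_i'+t[a,Q_i]=O(e^{-\kappa|t|}),\qquad Q_i^2-Q_i=O(e^{-\kappa|t|}).$$
Since $a$ is Hermitian, $|\Psi|\le Ce^{C|\mathrm{Re}\,t|}$. Therefore the continuous function $W_i=\exp\big(t\int_0^xa_i\big)\,Q_i\Psi$ satisfies
$$W_i'=-t(a-a_i)Q_i\,W_i+O\big(|t|\,e^{-\kappa|t|+C|\mathrm{Re}\,t|}\big).$$
The coefficient $t(a-a_i)Q_i$ is bounded, because $(a-a_i)P_i=0$. By Gronwall's inequality, $W_i$ is bounded in the two sectors $|\mathrm{Re}\,t|\le\eta|t|$, for some $\eta>0$.

By the second assumption $W_i(l)=Q_i(l)\Psi(l)$. Summing over $i$, we see that $\Psi(l)$ is bounded in these sectors. It is an entire function of $t$ of exponential type, and the two remaining sectors have angles less than $\pi$. By the Phragmén–Lindelöf and Liouville theorems it is constant. Its value at $t=0$ is $1$. ∎

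### 3.3. Large Higgs fields

**3.3.1. Lemma.** *Let $f=\sum a_iP_i$ be an endomorphism of a holomorphic bundle over a disc, where the $P_i$ are holomorphic complementary projectors and the $a_i$ are distinct holomorphic functions. For $s>0$ let $h_s$ be a harmonic metric for the Higgs field $sf\,dz$, with Chern connection $D_s$. Then $|D_s^jP_i|_{h_s}\to0$ as $s\to\infty$, for each $j\ge1$ and at every point, including the crossings.*

*Proof.* Hitchin's equation reads $[D_z,D_{\bar z}]=-s^2[f,f^*]$. For a holomorphic endomorphism $g$ commuting with $f$ it gives
$$\partial_z\partial_{\bar z}|g|^2=|D_zg|^2+s^2|[f^*,g]|^2. \tag{3}$$
Put $q_i=P_i-P_i^*$, so that $|q_i|^2=2|P_i|^2-2\,\mathrm{rk}\,P_i$.

We first work on compact sets without crossings. Put $v=|f|^2-\sum\mathrm{rk}P_i\,|a_i|^2$. This is the squared norm of the nilpotent part in a Schur form of $f$, and $|[f^*,f]|\ge cv$ by Henrici's inequality. So (3) gives $\Delta v\ge cs^2v^2-C$. On a disc of radius $R$, comparison with $C's^{-1}+C's^{-2}(R^2-|z|^2)^{-2}$ shows that $v\to0$. Hence $f$ is bounded and asymptotically normal. The $P_i$ are Lagrange polynomials in $f$, so $q_i\to0$.

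We have $q_i=P_i^*q_i+q_iP_i^*+q_i^2$. So the diagonal blocks of $q_i$ with respect to $P_i^*$ and $1-P_i^*$ are $O(|q_i|^2)$. On the off-diagonal blocks $\mathrm{ad}f^*$ has a bounded inverse. Hence, for large $s$,
$$|[f^*,P_i]|=|[f^*,q_i]|\ge c|q_i|.$$
By (3), $\Delta|q_i|^2\ge cs^2|q_i|^2$, and the maximum principle gives $|q_i|\le Ce^{-cs}$.

By (3), $|q_i|^2$ is subharmonic on the whole disc. So the same bound holds near the crossings.

It remains to estimate derivatives. Call a quantity *small* if it is exponentially small in $s$ on a smaller disc. The curvature is $s^2\sum a_i\bar a_j[P_i,q_j]$, so it is small. Take a unitary Coulomb gauge [U], with connection form $A$, and fix $r>2$. Suppose that the $q_i$ are small and the $P_i$ are bounded in $W^{k,r}$ (in $L^\infty$ if $k=0$). Then the curvature is small in $W^{k,r}$, so $A$ is small in $W^{k+1,r}$. The equation $\partial_{\bar z}P_i=-[A_{\bar z},P_i]$ shows that $P_i$ is bounded in $W^{k+1,r}$ and then that $\partial_{\bar z}P_i$ is small there. So $\Delta P_i$ and $\Delta q_i$ are small in $W^{k,r}$, and $q_i$ is small in $W^{k+2,r}$.

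By induction, $A$ and the $q_i$ are small with all derivatives. Since $D_{\bar z}P_i=0$ and $D_zP_i=D_zq_i$, the lemma follows. ∎

## §4 Proof of Theorem 1.1.1

We shall find, in any non-empty open set $U\subset\mathcal R$, a representation which is unitary on $[H,H]$.

### 4.1. Choice of a generic point

Among the strata which meet $U$, let $Z$ be the one with the least index $j$. Then $U\cap Z$ is open in $U$, so we may assume $U\subset Z_0$. By Lemma 2.3.1, $U$ is open in the fixed point set of an anti-holomorphic involution of the complex manifold $Z_0$. Consequently, a holomorphic function on $Z_0$ which vanishes on $U$ near a point of $U$ vanishes identically near that point.

Let $m$ be the largest number of distinct eigenvalues of $\theta_p(v)$ for $p\in U$ and $v\in TF$. Suppose that it is attained at $p_0$ and $v_0\in T_{x_0}F$. Shrinking $U$ around $p_0$, we may assume that $\theta_p(v_0)$ has $m$ distinct eigenvalues for all $p\in U$.

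Choose real analytic paths $\gamma_1,\dots,\gamma_r\colon[0,1]\to F$ which begin and end at $x_0$ with velocity $v_0$ and which generate $\pi_1(F,x_0)$. They exist by polynomial approximation in a Euclidean space containing $F$, followed by an analytic retraction onto $F$. Each of them extends to a holomorphic map from a neighborhood of $[0,1]$ in $\mathbb C$ to $X$.

**4.1.1. Lemma.** *The point $p_0\in U$ can be chosen so that the following holds for each $\gamma=\gamma_1,\dots,\gamma_r$. Near $\{p_0\}\times[0,1]$ in $Z_0\times\mathbb C$,*
$$f(p,z):=\theta_p(\dot\gamma(z))=\sum_{i=1}^m a_i(p,z)P_i(p,z),$$
*with holomorphic functions $a_i$ and holomorphic complementary projectors $P_i$. The crossings form finitely many disjoint holomorphic graphs $z=z_\nu(p)$, and $z_\nu(p)$ is real for $p\in U$.*

*Proof.* The conclusion is open in $p_0$, so we may treat the paths one at a time.

For $p\in U$ and real $z$, the matrix $f$ is Hermitian with at most $m$ distinct eigenvalues. By analytic continuation, its minimal polynomial has degree at most $m$ everywhere. The function
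$$\delta(p,z)=\det(\mathrm{tr}f^{\,i+j})_{0\le i,j<m}$$
vanishes exactly where $f$ has fewer than $m$ distinct eigenvalues. It is real for $p\in U$ and real $z$, and it does not vanish at $z=0,1$.

By Weierstrass preparation, the zeros of $\delta(p,\cdot)$ near $[0,1]$ are the roots of a monic polynomial depending holomorphically on $p$. Move $p_0$ in $U$ to a point where the number of its distinct roots is maximal. Near this point the roots form disjoint holomorphic graphs. A root which is real at $p_0$ stays real on $U$, by symmetry.

Put $\zeta=z-z_\nu(p)$. Near the graph, the eigenvalues and eigenprojectors of $f$ are Laurent series in a root of $\zeta$, with coefficients holomorphic in $p$. By Rellich's theorem, an analytic Hermitian matrix function of one real variable has analytic eigenvalues and eigenprojectors [Ka, II.6]. So the coefficients of the negative and fractional powers vanish on $U$. Hence they vanish identically. ∎

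### 4.2. Absence of poles

**4.2.1. Proposition.** *For the harmonic bundle $p_0$, the formal projectors of $\varepsilon D+\phi$ along each of the paths $\gamma_1,\dots,\gamma_r$ have no poles.*

*Proof.* Identify $Z$ near $p_0$ with a product, with coordinates $(p,\lambda)$. Pull the universal family back by $\gamma$, and trivialize it near a crossing $z=z_\nu(p)$. We get holomorphic operators
$$\lambda\frac d{dz}+B(p,\lambda,z),\qquad B(p,0,z)=f(p,z).$$
Their formal projectors $\sum_k\lambda^k\Pi_{i,k}(p,z)$ have meromorphic coefficients, with poles at most on the crossing. We claim that there are no poles.

Otherwise fix $i$, and let $k\ge1$ be the least index for which $\Pi_{i,k}$ has a pole. Write its leading polar term as $\Lambda(p)(z-z_\nu(p))^{-d}$. The function $\Lambda$ is holomorphic and not identically zero. So we can fix $p=(E,\theta)\in U$ with $\Lambda(p)\ne0$. Put $x_1=z_\nu(p)$, a real number.

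The coefficients of index less than $k$ are holomorphic in $(p,z)$. Therefore, on *any* local holomorphic section of $Z\to\mathbb C$ through $p$, the first singular coefficient of the formal projector has index $k$ and leading term $\Lambda(p)(z-x_1)^{-d}$. On the real axis this remains true in any smooth frame depending holomorphically on $\lambda$, if $\Lambda(p)$ is regarded as an endomorphism of the fiber. It also remains true after a change of parameter $\varepsilon=\lambda+O(\lambda^2)$.

We apply this to the sections
$$\lambda\mapsto s^{-1}\cdot\sigma_{sp}(s\lambda),\qquad s>0 .$$
They all pass through $p$, and they lie in $Z$ by 2.2. Explicitly, they are $(\bar\partial+\lambda s^2\theta^*,\ \lambda\partial+\theta)$, where $\partial$ and $\theta^*$ are taken with respect to $h_s$. By Lemma 2.3.1, the corresponding operator along the real path is $\lambda D_s+(1+s^2\lambda^2)\phi$. It is proportional to $\varepsilon D_s+\phi$, where $\varepsilon=\lambda/(1+s^2\lambda^2)$. Thus, *for every $s$, the $k$-th coefficient of the formal projector of $\varepsilon D_s+\phi$ has the same leading term $\Lambda(p)(x-x_1)^{-d}$.*

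Choose along the real path a unitary frame which is adapted to the $P_i$ and parallel for the block diagonal part of $D_s$. In this frame $\phi$ is a diagonal matrix independent of $s$, and
$$D_s=\frac d{dx}+A_s,\qquad A_s=\sum_i(D_sP_i)P_i .$$
Apply Lemma 3.3.1 to the pull-back of $(E,s\theta,h_s)$ by $\gamma$. It shows that $A_s$ and all its derivatives tend to zero at $x_1$ as $s\to\infty$.

By equations (1), the $k$-th coefficient of the formal projector is a polynomial in the entries of $A_s$ and their derivatives. The coefficients of this polynomial are meromorphic functions independent of $s$. It has no constant term, because $\Pi_i=P_i$ when $A_s=0$. Hence its Laurent coefficient of order $-d$ at $x_1$ tends to zero, that is, $|\Lambda(p)|_{h_s}\to0$.

By Lemma 2.3.1(3) this norm does not depend on $s$. So $\Lambda(p)=0$, a contradiction. This proves the claim. Restricting it to the section $\sigma_{p_0}$ gives the proposition. ∎

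### 4.3. End of the proof

We work with the harmonic bundle $p_0$ and its monodromy $\rho_0$. Choose coordinates on $F$ near $x_0$ with $\partial_1=v_0$. (If $m=1$, we take any $v_0\ne0$ from the start.) Lemma 3.1.1 gives formal projectors $\Pi_1,\dots,\Pi_m$ near $x_0$ which commute with $\varepsilon D+\phi$ in all directions.

Near either end of $\gamma_j$, the endomorphism $\phi(\dot\gamma_j)$ commutes with the leading terms of these projectors. Its spectra on their images are disjoint, and it has at most $m$ distinct eigenvalues. So the leading terms are its eigenprojectors. By uniqueness, the formal projectors along $\gamma_j$ agree near each end with $\Pi_1,\dots,\Pi_m$, in some order.

Thus $\gamma_j$ determines a permutation of $\{1,\dots,m\}$ and $m$ real periods $\int a_i\,dx$. These data define a homomorphism
$$\mu\colon\Phi\to\mathbb R^m\rtimes S_m,$$
where $\Phi$ is the free group on $\gamma_1,\dots,\gamma_r$. Let $w\in\ker\mu$, and take a $D$-parallel unitary frame along the corresponding piecewise analytic loop. By Proposition 4.2.1, the assumptions of Lemma 3.2.1 hold. So the monodromy of $D+t\phi$ along $w$ is independent of $t$. Comparing $t=2$ with $t=0$, we find that $\rho_0(w)$ is unitary.

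The subgroup $\Phi'=\mu^{-1}(\mathbb R^m)$ has index at most $n!$, so its image in $\pi_1(F)$ contains $H$. Also $[\Phi',\Phi']\subset\ker\mu$. Hence
$$|\mathrm{tr}\,\rho_0(g)|\le n\quad\text{for all }g\in[H,H]. \tag{4}$$
Since $U$ was arbitrary, (4) holds on a dense subset of $\mathcal R$, and so on all of $\mathcal R$. The group $H$ only decreases as $n$ grows. Passing to composition factors, we get (4) for every $n$-dimensional representation $\rho$ of $\pi_1(Y)$.

Put $N=[H,H]$. Applying (4) to all powers of $g\in N$ shows that the eigenvalues of $\rho(g)$ have absolute value $1$. So each composition factor of $\rho|_N$ has bounded traces, and it is bounded by Burnside's theorem. Hence the closure of $\rho(N)$ lies in an extension of a compact group by a unipotent group, and is amenable.

The subgroup $N$ is normal in $\pi_1(F)$ with virtually abelian quotient. Therefore the closure of $\rho(\pi_1(F))$ is amenable too. If $\rho(\pi_1(F))$ is discrete, it contains no free group of rank $2$, and it is virtually solvable by the Tits alternative. ∎

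## §5 Proof of Theorem 1.1.2

A representation lies in the same connected component as its semisimplification, so it suffices to deform a point $p=(E,\theta)\in\mathcal R$. The points $sp$ lie in $\mathcal R$ by Lemma 2.3.1. Since the Hitchin map is proper [S2], they converge as $s\to0$ to a polystable Higgs bundle with nilpotent Higgs field $\theta_0$.

The homeomorphism of 2.1.1(1) extends to semisimple representations [S2], and those which factor through $\pi_1(Y)$ form a closed subset. So Lemma 2.3.1(2) applies to the stable summands of the limit. On $TX_{\mathbb R}$ the field $\theta_0$ is then both Hermitian and nilpotent, hence zero. Being holomorphic, it vanishes identically, and the limit is unitary. As $GL_n(\mathbb C)$ is connected, the representation variety and the character variety have the same connected components. This proves the first assertion.

Now let $\pi_1(Y)$ have property (T). Then $H^1(Y;\mathrm{End}\,V)=0$ for every unitary local system $V$. So the orbit of a unitary representation is open and closed, and by the first assertion every representation is conjugate to a unitary one.

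Let $V$ be irreducible. The involution $\mathrm{conj}^*$ exchanges the Hodge summands $H^{1,0}$ and $H^{0,1}$ of $H^1(X;\mathrm{End}\,V)$. Its invariant part is $H^1(Y;\mathrm{End}\,V)=0$. Hence $H^1(X;\mathrm{End}\,V)=0$. In particular $b_1(X)=0$, and $\det V$ has finite order.

By the theorem of Esnault and Groechenig [EG], an irreducible cohomologically rigid local system with finite determinant is defined over a ring of algebraic integers. All Galois conjugates of $V$ are unitary, so its monodromy is finite. ∎

## §6 Proof of Theorem 1.1.3

### 6.1. Real ball quotients

Normalize the metric of the ball to have curvature in $[-4,-1]$. Each component of the preimage of $X_{\mathbb R}$ in the ball is a real hyperbolic plane, fixed by a lift of $\mathrm{conj}$. If two such planes are at distance $d$, the product of the two lifts is a non-trivial deck transformation which moves some point by at most $2d$. So if the injectivity radius exceeds $2R$, then $X_{\mathbb R}$ has an embedded tubular neighborhood of radius $R$.

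To get examples, take the special unitary group of the form $|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ over $\mathbb Z[\sqrt2,i]$. It is a cocompact lattice. Its principal congruence subgroups of level $q\in\mathbb N$ are invariant under complex conjugation. For large $q$ they give nonsingular real surfaces with real points, and the injectivity radius tends to infinity with $q$.

### 6.2. Curvature in the tube

Multiplication by $i$ identifies the unit normal bundle of $X_{\mathbb R}$ with its unit tangent bundle. Let $X_1,X_2,X_3$ be the standard local frame of the latter, where $X_1$ is the geodesic field and $X_3$ is vertical. Then $[X_j,X_k]=n_iX_i$ for cyclic $(i,j,k)$, with $(n_1,n_2,n_3)=(1,1,-1)$. Let $\omega_i$ be the dual coframe. We consider metrics
$$dr^2+f_1(r)^2\omega_1^2+f_2(r)^2\omega_2^2+f_3(r)^2\omega_3^2 .$$
By the Jacobi equation, the metric of $X$ is given by $f=(\cosh2r,\cosh r,\sinh r)$. In $Y$ the normal circles have $\omega_3$-length $\pi$.

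Put
$$h_i=\frac{f_i'}{f_i},\qquad \ell_i=\frac{n_if_i}{f_jf_k},\qquad \mu_i=\tfrac12(\ell_j+\ell_k-\ell_i).$$
Use the orthonormal frame $e_0=\partial_r$, $e_i=X_i/f_i$. By the Gauss and Codazzi equations, the curvature operator splits into three blocks, spanned by $e_0\wedge e_i$ and $e_j\wedge e_k$. Their diagonal entries are
$$K_{0i}=-h_i'-h_i^2,\qquad K_{jk}=\ell_i\mu_i-\mu_j\mu_k-h_jh_k .$$
Their off-diagonal entries are, up to a common sign,
$$M_i=\mu_j(h_k-h_i)+\mu_k(h_j-h_i).$$
A decomposable bivector $\sum(x_i\,e_0\wedge e_i+y_i\,e_j\wedge e_k)$ satisfies $\sum x_iy_i=0$. So the sectional curvature is negative provided that all $K_{0i}$ and $K_{jk}$ are negative and, for some number $\beta$,
$$(M_i-\beta)^2<K_{0i}K_{jk}\qquad(i=1,2,3). \tag{5}$$

**6.2.1. Lemma.** *There are $R>0$ and functions $f_i$ defining a negatively curved metric, such that $f=(3\cosh r,3\cosh r,2\sinh r)$ near $r=0$ and $f=(\cosh2r,\cosh r,\sinh r)$ for $r\ge R-1$.*

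*Proof.* For the first triple put $\nu=\sinh r/(9\cosh^2r)$, so that $0\le\nu\le\frac1{18}$. Then
$$K_{0i}=-1,\qquad K_{23}=K_{31}=\nu^2-1,\qquad K_{12}=-\tanh^2r-\frac1{9\cosh^2r}-3\nu^2\le-\frac19,$$
$$M_1=M_2=-\frac1{9\cosh^3r},\qquad M_3=\frac2{9\cosh^3r}.$$
So (5) holds with $\beta=0$, uniformly for all $r\ge0$.

The curvature is a polynomial in $\ell_i,h_i,h_i'$. Consider the values $h_i'=0$, $\ell_2=\ell_3=0$, $h_2=h_3=1$, together with one of the following.

(a) $\ell_1=0$ and $1\le h_1\le2$. All $M_i$ vanish, and the diagonal entries are negative.

(b) $h_1=2$ and $0\le\ell_1\le2$. Then
$$K_{01}=-4,\quad K_{02}=K_{03}=-1,\quad K_{23}=-1-\tfrac34\ell_1^2,\quad K_{12}=K_{31}=\tfrac14\ell_1^2-2,$$
and $M=(-\ell_1,\frac12\ell_1,\frac12\ell_1)$. So (5) holds with $\beta=\frac12\ell_1$.

These values form a compact set, so the curvature is negative in a neighborhood of it. For large $r$ the first triple lies in this neighborhood. We modify it in three steps without leaving the neighborhood.

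First, over a long interval, we change the bounded functions $\log f_i-r$ slowly until $f=(e^r,\cosh r,\sinh r)$. During this step $\ell_i=O(e^{-r})$.

Next we raise $h_1$ slowly from $1$ to $2$. This takes an interval of fixed length, so $\ell_1$ stays small if we start far enough out. We remain near (a).

Finally we raise $\log(f_1/\cosh2r)$ slowly from its negative value to $0$. Then $h_1$ is close to $2$ and $0<\ell_1\le2\coth2r$, so we remain near (b). ∎

### 6.3. End of the proof

Suppose that the injectivity radius of $X$ exceeds $2R$. Use the metric of Lemma 6.2.1 in the image of the tube in $Y$, and the metric of $X$ elsewhere. Near $r=0$ the normal circles in $Y$ have length $2\pi\sinh r$, and $f_1=f_2$ is even in $r$. So this is a smooth negatively curved metric on $Y$.

Near $X_{\mathbb R}$ the metric is invariant under local rotations of the normal discs. Hence each component $F$ of $X_{\mathbb R}$ is totally geodesic, and $\pi_1(F)\to\pi_1(Y)$ is injective. Since $F$ is a closed hyperbolic surface, $\pi_1(F)$ is not virtually solvable. By Theorem 1.1.1, $\pi_1(Y)$ has no discrete faithful representation. A discrete faithful representation of a subgroup of finite index would induce one of the whole group, so these do not exist either. ∎
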